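\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dcl}{\operatorname{dcl}}
\numberwithin{equation}{section}

\begin{document}

\title{Urysohn's Metric Space and the Ultrahomogeneous Length Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete length space in which every isometry between subsets of at most four points extends to an isometry of $M$. We prove that $M$ is a Euclidean, hyperbolic or spherical space of some (possibly infinite) dimension, a universal $\R$-tree, or an Urysohn space with prescribed bounds on its diameter and on the perimeters of its triangles. Three points do not suffice. As a consequence, we list the theories of length spaces that eliminate quantifiers in the empty continuous signature. We also show that Goldbring's dichotomy for definable functions on the Urysohn sphere holds, up to an antipodal map, in all of these theories except that of the Hilbert sphere.
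\end{abstract}

\maketitle

\section{Introduction}

One expects a structure with very few definable relations to belong to a short list. The standard example is the theorem of Lachlan and Woodrow \cite{LW}, which lists the countable graphs with quantifier elimination. Geometry has an older problem of the same kind, going back to Helmholtz and Lie: in which spaces can figures be moved freely? Call a metric space \emph{$n$-point homogeneous} if every isometry between subsets of at most $n$ points extends to an isometry of the space onto itself, and \emph{ultrahomogeneous} if this holds for all $n$. In continuous logic the two problems meet, since a bounded metric space eliminates quantifiers exactly when the monster model of its theory is ultrahomogeneous.

Some geometric hypothesis is needed, as any ultrahomogeneous graph becomes an ultrahomogeneous metric space with distances $1$ and $2$. The customary one is that the space be a \emph{length space}, meaning that the distance between two points is the infimum of the lengths of the paths joining them. By theorems of Busemann \cite{Bus1} and Tits \cite{Tits}, a \emph{locally compact} three-point homogeneous length space is Euclidean, hyperbolic or spherical. Without local compactness there are Hilbert space and its curved versions, but also Urysohn's universal space \cite{Ury} and its diameter $1$ version, the Urysohn sphere. A theorem of Goldbring \cite{Gold} shows how far apart these two kinds of example lie: a definable function on the Urysohn sphere is a coordinate projection or has relatively compact range, whereas on the Hilbert sphere one can define reflections and rotations. One would like to know whether anything lies in between.

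So far, classifications without local compactness have assumed that isometries between \emph{arbitrary} subsets extend. Birkhoff \cite{Bir} treated such spaces when geodesics are locally unique and do not branch. Lebedeva and Petrunin \cite{LP1,LP2} recently removed these restrictions, finding only the finite-dimensional classical spaces and the universal trees of finite valency. That homogeneity assumption excludes both Hilbert space and Urysohn's space. In \cite[Section 3]{LP1}, Lebedeva and Petrunin list the known ultrahomogeneous length spaces and ask for further examples or a classification.

The present paper gives the classification, and from four-point homogeneity alone. Apart from the spaces of constant curvature and the universal trees, there are only Urysohn spaces with a bound $D$ on distances and a bound $C$ on perimeters of triangles. The spaces with $C<3D$ are not in the list of \cite{LP1}, but they are the natural continuous versions of graphs in Cherlin's catalogue \cite{Ch}, and their construction is routine. The work lies in showing that there is nothing else, and above all that a failure of uniqueness of short geodesics forces the full Urysohn extension property.

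We state the structure theorem in Section 2 and prove it in Sections 3 and 4. In Section 5 we characterize Urysohn's spaces without reference to universality, and we draw the consequences for quantifier elimination and definable functions.

\bigskip
\noindent\textbf{Notations and Background}
\medskip

We write $|xy|$ or $d(x,y)$ for distance, $B(x;r)$ and $\bar B(x;r)$ for open and closed balls, and
$$\per(x,y,z)=|xy|+|yz|+|zx|,\qquad I(x,y)=\{z \ : \ |xz|+|zy|=|xy|\}.$$
A \emph{median} of $(x,y,z)$ is a point of $I(x,y)\cap I(y,z)\cap I(z,x)$. We write $x\le_a y$ if $x\in I(a,y)$. This is a partial order, and if $x\le_a y$ then $I(x,y)=\{z : x\le_a z\le_a y\}$. A \emph{geodesic} is an isometric embedding of an interval. By Menger's theorem, a complete space in which $I(a,b)\neq\{a,b\}$ for all $a\ne b$ is geodesic. Two tuples are \emph{congruent} if corresponding distances agree. To \emph{transport} a configuration is to apply an isometry supplied by homogeneity.

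A \emph{space form} is a nonzero real Hilbert space, or the hyperbolic space or round sphere (of any curvature, with its length metric) having such a space as tangent space. Circles are included. For each cardinal $\mu\geq 3$ there is a unique complete $\R$-tree $T_\mu$ with valency $\mu$ at every point, and its isometry group is transitive; see \cite{MNO,DP}. These trees are not separable.

We use one substantial classical theorem. A \emph{$G$-space} is a complete, locally compact geodesic space in which geodesics can locally be prolonged and do not branch.

\begin{fact}[Busemann's local bisector theorem, {\cite[\S\S46--47]{Bus2}}]\label{F:bus}
Suppose that every point of a $G$-space has a neighborhood in which $|px|=|qx|$, $|py|=|qy|$ and $z\in I(x,y)$ imply $|pz|=|qz|$. Then every point has a neighborhood isometric to a ball in a finite-dimensional space form.
\end{fact}

Continuous logic appears only in Section 5, where we follow \cite{BBHU}.

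\section{Structure Theorem for Homogeneous Length Spaces}

We first describe the spaces of Urysohn type. Fix $D\in(0,\infty]$ and $C$ with $2D\le C\le 3D$. A \emph{$(D,C)$-space} is a nonempty metric space in which all distances are at most $D$ and all perimeters are at most $C$. For a subset $A$ of such a space, let $K(A)$ be the convex set of functions $f:A\to\R$ such that, for all $a,b\in A$,
\begin{equation}\label{E:K}
0\le f(a)\le D,\qquad |f(a)-f(b)|\le |ab|\le f(a)+f(b)\le C-|ab|.
\end{equation}
These functions describe the one-point extensions of $A$ that are again $(D,C)$-spaces. We write $\|\cdot\|$ for the supremum norm on $A$, and $d_x$ for the function $a\mapsto|xa|$. A point $x$ \emph{realizes} $f$ if $d_x=f$ on $A$. A $(D,C)$-space is \emph{$(D,C)$-injective} if every $f\in K(A)$ is realized, for every finite subset $A$.

\begin{lemma}\label{L:amalg}
Let $A$ be a nonempty finite subset of a $(D,C)$-space, $x$ a point of the space, and $f\in K(A)$. Then $f$ extends to an element of $K(A\cup\{x\})$ whose value at $x$ is $\|f-d_x\|$.
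\end{lemma}

\begin{proof}
Put $g=d_x$ and $r=\|f-g\|\le D$. For $b\in A$, we must show that $r,f(b),g(b)$ satisfy the triangle inequalities and have sum at most $C$. This is symmetric in $f$ and $g$, so assume $r=f(a)-g(a)$. Then
$$|f(b)-g(b)|\le r\le f(b)+|ab|-g(a)\le f(b)+g(b)$$
and $r+f(b)+g(b)\le f(a)+f(b)+|ab|\le C$.
\end{proof}

\begin{prop}\label{P:exist}
Up to isometry there is a unique complete separable $(D,C)$-injective space $\U(D,C)$. It is geodesic and ultrahomogeneous, its diameter is $D$, and the supremum of its perimeters is $C$.
\end{prop}

\begin{proof}
We follow Urysohn's construction. By Lemma \ref{L:amalg}, we can adjoin one point at a time to obtain a countable $(D,C)$-space $X_0$ realizing a dense subset of $K(A)$ for each finite $A\subseteq X_0$. Let $X$ be its completion, $A\subseteq X$ finite, $f\in K(A)$ and $\epsilon>0$. Extending $f$ to points of $X_0$ close to those of $A$, we find $x$ with $\|f-d_x\|\le\epsilon$. Applying this to the extension given by Lemma \ref{L:amalg}, we find $x'$ with $\|f-d_{x'}\|\le\epsilon/2$ and $|xx'|\le2\epsilon$. Repeating gives a Cauchy sequence whose limit realizes $f$. Uniqueness and ultrahomogeneity follow by back-and-forth, and the other assertions follow from injectivity.
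\end{proof}

Thus $\U(\infty,\infty)$ is the Urysohn space and $\U(1,3)$ is the Urysohn sphere. In $\U(D,2D)$ each point $x$ has a unique \emph{antipode} $x^*$, and $|x^*y|=D-|xy|$ for all $y$. We can now state the main theorem.

\begin{thm}\label{T:main}
Let $M$ be a complete, four-point homogeneous length space with more than one point. Then exactly one of the following holds:
\begin{enumerate}
\item $M$ is a space form;
\item $M$ is isometric to $T_\mu$ for some cardinal $\mu\ge3$;
\item $M$ is $(D,C)$-injective, where $D$ is its diameter and $C$ is the supremum of its perimeters.
\end{enumerate}
In case (3), if $M$ is separable, then it is isometric to $\U(D,C)$.
\end{thm}

The cases are exclusive: short geodesics fail to be unique only in (3), and geodesics branch in (2) but not in (1). For nonseparable $M$, case (3) determines $M$ up to back-and-forth equivalence.

\begin{rmk}
Like the space forms and the spaces $\U(D,C)$, the trees $T_\mu$ are ultrahomogeneous. Indeed, gluing $\mu$ copies of a closed branch of $T_\mu$ at their roots gives $T_\mu$ again, so all closed branches are isometric as pointed spaces. An isometry between finite sets therefore extends first to their convex hulls and then branch by branch.
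\end{rmk}

\begin{rmk}\label{R:three}
Four cannot be replaced by three. The measure algebra of $[0,1]$, in which $d(E,F)$ is the measure of $E\triangle F$, is a complete geodesic space. It is three-point homogeneous, since the maps $E\mapsto E\triangle F$ are isometries and a triple $(\emptyset,E,F)$ is determined up to automorphism by its distances. Its short geodesics are not unique, so (1) and (2) fail. Each triple has exactly one median, so (3) fails as well.
\end{rmk}

Until the end of Section 4, $M$ is as in Theorem \ref{T:main} and $D\in(0,\infty]$ is its diameter. We need three preparatory lemmas.

\begin{lemma}\label{L:geod}
$M$ is geodesic.
\end{lemma}

\begin{proof}
Suppose not. By Menger's theorem and rescaling, we have $a,b$ with $|ab|=1$ and $I(a,b)=\{a,b\}$. Put $e(x)=|ax|+|xb|-1$. Then $e>0$ off $\{a,b\}$, and $e(x)<c$ if and only if $x$ lies on a path from $a$ to $b$ of length less than $1+c$. Put $\delta=1/100$, and call a point \emph{remote} if it is at distance at least $\delta$ from $a$ and from $b$.

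\emph{Claim. There is $\eta>0$ such that, whenever the points $y_n$ are remote, $e(y_n)\to0$ and $|y_nz_n|<\eta$, we have $e(z_n)\to0$.}

Otherwise, take a counterexample for each $\eta=1/k$, pass to a subsequence along which $|ay_n|$ converges and $e(z_n)$ is bounded away from $0$, and let $t\in[\delta,1-\delta]$ be a cluster point of the limits. Then for every $\eta\in(0,\delta/2)$ there is $c\in(0,\eta)$ with the following property: the strip $\{x: t-\eta<|ax|<t+\eta\}$ contains paths $\beta$ of length less than $\eta$ along which $e$ passes from an arbitrarily small value to $c$.

Suppose $|ay|=|ay'|=t$ and $e(y),e(y')<c$. Take a path from $a$ to $b$ through $y$ of length less than $1+c$, parametrized by arc length, and let $\alpha$ be its restriction to $[t-\eta,t+2\eta]$. Then $\alpha$ crosses the strip and stays within $2\eta$ of $y$. On $\alpha$, the function $e$ is less than $c$ and has a positive minimum. Define $\alpha'$ from $y'$ in the same way, and choose $\beta$ starting below both minima. Under the map $x\mapsto(|ax|,e(x))\in\R^2$, the image of $\beta$ must meet the images of $\alpha$ and $\alpha'$. Points with the same image are conjugate under the isometries fixing $a$ and $b$. Hence such an isometry moves $y'$ to within $5\eta$ of $y$. As $\eta$ was arbitrary, we can build a Cauchy sequence $y_n$ with $|ay_n|=t$ and $e(y_n)\to0$. Its limit lies in $I(a,b)\setminus\{a,b\}$. This contradiction proves the claim.

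Call a path \emph{good} if it has length at most $2$ and consists of remote points. Applying the claim a bounded number of times, we see that $e$ is as small as we like along a good path, provided it is small enough at the initial point. So there are three points $y_1,y_2,y_3$ at distance $1/10$ from $a$, with rapidly decreasing values of $e$, no two of which are joined by a good path.

Now transport an approximate midpoint of $a$ and $b$ to $a$. This gives $p,q$ with $|pq|=1$ and $|ap|=|aq|\geq 1/2$ as close to $1/2$ as we like. By the previous paragraph, applied to $(p,q)$ in place of $(a,b)$, we can ensure that $|py_i|+|y_iq|<1+2\delta$ for each $i$. Then two of the $y_i$ are joined to the same one of $p,q$, say $p$, by paths of length less than $1/2+\delta$. The point $w$ at arc length $s$ from $y_i$ on such a path satisfies
$$\max(1/10-s,\ s-\delta)\le|aw|\le 3/5+\delta,$$
so it is remote. The two paths together form a good path, a contradiction.
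\end{proof}

\begin{lemma}\label{L:prolong}
If $s,t\in[0,\infty)$ and $s+|xy|+t\le D$, then there are $a,b$ with $|ax|=s$, $|yb|=t$ and $|ab|=s+|xy|+t$.
\end{lemma}

\begin{proof}
By two-point homogeneity, it suffices to find some geodesic of length $s+|xy|+t$. This is clear if the length is less than $D$. If $D<\infty$, repeated prolongation then gives a geodesic on $[0,D)$, which extends to $[0,D]$ by completeness.
\end{proof}

Let $A\subseteq M$ be finite and nonempty, and let $\sigma\in\{-1,1\}^A$. A \emph{$\sigma$-move from $x$} is a point $x'$ with $|x'a|=|xa|+\sigma(a)|xx'|$ for all $a\in A$. Its \emph{length} is $|xx'|$. Every point of $I(x,x')$ is then a $\sigma$-move from $x$. So is every $\sigma$-move from $x'$, and the lengths add.

\begin{lemma}\label{L:moves}
Let $T>0$. Either there is a $\sigma$-move of length $T$ from $x$, or there is a shorter one from which there is no $\sigma$-move of positive length.
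\end{lemma}

\begin{proof}
Suppose that all $\sigma$-moves from $x$ are shorter than $T$. Make successive $\sigma$-moves, each at least half as long as the supremum of the lengths available. Their lengths are summable, so they converge to a $\sigma$-move $x'$. A $\sigma$-move of positive length from $x'$ would have been available at every stage, contradicting summability.
\end{proof}

As in \cite{Bir} and \cite{LP2}, the proof now depends on whether short geodesics are unique.

\section{The Case of Non-Unique Geodesics}

In this section, we assume that there are arbitrarily close pairs of points joined by more than one geodesic, and we prove that $M$ is $(D,C)$-injective.

A \emph{$(u,v)$-parallelogram} is a quadruple $(m,x,j,y)$ with
$$|mx|=|yj|=u,\qquad |my|=|xj|=v,\qquad |mj|=u+v.$$
Its \emph{width} is $|xy|$. It is a \emph{rectangle} if the width has the largest possible value $u+v$, and a \emph{square} if moreover $u=v>0$. Our assumption supplies only parallelograms that may be very thin. The heart of the proof is to produce a square.

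For $|s|\le t$, let $r(s,t)$ be the infimum of $u+v$ over the $(u,v)$-parallelograms of width $t$ with $u-v=s$. Note that $r(s,t)=r(-s,t)\ge t$.

\begin{lemma}\label{L:small}
As $t\to0$, we have $r(s,t)\to0$ uniformly in $s$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta:[0,\ell]\to M$ be geodesics from $m$ to $j$, with $\ell$ as small as we like and $d(\alpha(\tau_0),\beta(\tau_0))=2\delta>0$. Then $\tau_0+\delta\le\ell$. For $0\le s\le t\le\delta$, the function $d(\alpha(\tau+s),\beta(\tau))$ equals $s$ at $\tau=0$ and is at least $\delta$ at $\tau_0$. So there are $x,y\in I(m,j)$ with $|xy|=t$ and $|mx|-|my|=s$. Prolonging at one end by at most $\ell$, we can arrange that $|mx|=|yj|$. Thus $r(s,t)\le2\ell$.
\end{proof}

Fix $a\in M$ and $R>0$ with $3R<D$. We write $\le$ for $\le_a$ and call $h(x)=|ax|-R$ the \emph{height} of $x$. A \emph{$(u,v)$-valley} for $(x,y)$ is a point $m\le x,y$ with $|mx|=u$ and $|my|=v$. A \emph{$(u,v)$-peak} is a point $j\ge x,y$ with $|xj|=v$ and $|yj|=u$. Fix $\eta\in(0,R/4)$ such that $r(s,t)<R/4$ whenever $t\le\eta$.

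\begin{lemma}\label{L:flip}
Suppose that $|h(x)|,|h(y)|,|xy|\le\eta$, and let $u,v\ge0$ satisfy $u-v=h(x)-h(y)$ and $u+v\le R/4$. The following are equivalent:
\begin{enumerate}
\item there is a $(u,v)$-parallelogram of width $|xy|$;
\item $(x,y)$ has a $(u,v)$-valley;
\item $(x,y)$ has a $(u,v)$-peak.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a parallelogram $(m_0,x_0,j_0,y_0)$ as in (1), choose $a_0$ with $m_0\in I(a_0,j_0)$ and $|a_0m_0|=|ax|-u$. Then $(a_0,x_0,y_0)$ is congruent to $(a,x,y)$, and transport gives (2) and (3). Conversely, (2) and (3) together give (1).

It remains to see that (2) and (3) are equivalent. By the choice of $\eta$ and the previous paragraph, $(x,y)$ has some peak $j$ with $|xj|+|yj|\le R/4$. If (3) holds, let $j$ be the given peak. Since $|aj|\le|ax|+|ay|<D$, there is $b\ge j$ with $|ab|=|ax|+|ay|$. Then $|bx|=|ay|$ and $|by|=|ax|$, so some isometry exchanges $a$ with $b$ and $x$ with $y$. It reverses the order on $I(a,b)$. Hence it exchanges the $(u,v)$-valleys with the $(u,v)$-peaks lying below $b$.
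\end{proof}

The first step of this proof also shows that, for $|s|\le t\le\eta$, there are $x,y$ with $h(x)=0$, $h(y)=-s$ and $|xy|=t$.

Lemma \ref{L:flip} plays the role of the quadrangle condition in metric graph theory \cite{BC}. We use it to study a second metric. A \emph{zigzag} is a finite sequence in which consecutive points are comparable, so that each step goes up or down. Its \emph{length} is the sum of the lengths of its steps. Let $\rho(x,y)$ be the infimum of the lengths of the zigzags from $x$ to $y$. Then $\rho$ is a metric, $\rho\ge d$, and $\rho$ is invariant under the isometries fixing $a$. Fix $\theta\in(0,\eta/2)$ such that $r(s,t)<\eta/2$ whenever $t\le\theta$.

\begin{lemma}\label{L:rho}
Suppose that $|h(x)|\le\eta/2$ and $|xy|\le\theta$. Write $\rho(x,y)=u+v$ with $u-v=h(x)-h(y)$.
\begin{enumerate}
\item $\rho(x,y)=r(h(x)-h(y),|xy|)$.
\item Every sequence of downward steps of total length $u$ and upward steps of total length $v$, in any order, is followed by some zigzag from $x$ to $y$.
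\item $r(s,t)$ is strictly increasing in $t\in[|s|,\theta]$.
\item Every sequence of steps of total length at most $\theta/2$ is followed by a zigzag which starts at height $0$ and is shortest between its endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
In a zigzag from $x$ of length at most $\eta/2$, we may subdivide steps, merge consecutive steps in the same direction, and, by Lemma \ref{L:flip}, interchange adjacent steps in opposite directions. In particular, we may replace the zigzag by a single valley. Another application of Lemma \ref{L:flip} gives (1).

For (2), it now suffices to show that $(x,y)$ has a highest valley. Start from any valley and apply Lemma \ref{L:moves} with $A=\{x,y\}$ and $\sigma\equiv-1$. We obtain a valley $m$ with $I(m,x)\cap I(m,y)=\{m\}$. If $m_1$ were a higher valley, take $m_2\le m_1$ at the height of $m$. Then $(m_2,x,y)$ is congruent to $(m,x,y)$, but $m_1\in I(m_2,x)\cap I(m_2,y)$, contradicting homogeneity.

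For (3), let $|s|\le t'<t$, and take $x,y$ with $h(x)=0$, $h(y)=-s$ and $|xy|=t$. Slide both points toward their highest valley at unit speed. When one of them arrives, their distance is $|s|$, so at some time $\tau>0$ it is $t'$. By Lemma \ref{L:flip}, $r(s,t')\le r(s,t)-2\tau$.

For (4), apply (2) to two points of height $0$ at distance $\theta$, and take an initial part of the zigzag.
\end{proof}

Put $\psi(t)=r(0,t)$, so that $\rho=\psi\circ d$ on nearby points of height $0$.

\begin{lemma}\label{L:double}
For all sufficiently small $t$, we have $\psi(2t)=2\psi(t)$.
\end{lemma}

\begin{proof}
Let $\psi^*(t)=\sup_{|s|\le t}r(s,t)$, and take $t$ so small that $\psi^*(t)\le\theta/4$. Since $d$ has midpoints and $\rho$ is a metric, $\psi^*(2t)\le2\psi^*(t)$.

Now fix $s$ and write $r(s,t)=u+v$ with $u-v=s$. Take a shortest zigzag which starts at a point $p$ of height $0$, goes down $u$ and up $v$ to a point $z$, and then goes down $v$ and up $u$ to a point $q$. By parts (1) and (3) of Lemma \ref{L:rho}, $|pz|=|zq|=t$. Hence $|pq|\le2t$, and $\psi(2t)\ge\rho(p,q)=2r(s,t)$. We have shown that
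$$\psi(2t)\ge2\psi^*(t)\ge\psi^*(2t)\ge\psi(2t).$$
So $\psi=\psi^*$ near $0$, and the lemma follows.
\end{proof}

\begin{prop}\label{P:square}
There is $c>0$ such that $M$ contains a $(u,v)$-rectangle for all $u,v\in[0,c]$.
\end{prop}

\begin{proof}
We construct a square for $\rho$ at height $0$. Rescale so that $\theta\ge100$ and Lemma \ref{L:double} holds for $t\le2$. All points below then lie in the range of Lemma \ref{L:rho}. Call two tuples \emph{similar} if they have the same heights and the same $\rho$-distances. By that lemma and four-point homogeneity, similar pairs or triples are conjugate under an isometry fixing $a$. Such an isometry preserves $h$, $\le$ and $\rho$.

Choose $z_0,z_1,z_2$ of height $0$ with $\rho(z_0,z_1)=\rho(z_0,z_2)=2$ and $\rho(z_1,z_2)=4$. For $i=1,2$, choose $q_i\le z_0,z_i\le p_i$ with $h(q_i)=-1$ and $h(p_i)=1$. Since $z_0$ is a peak for $(q_1,q_2)$ and a valley for $(p_1,p_2)$, there are $q\le q_1,q_2$ of height $-2$ and $p\ge p_1,p_2$ of height $2$. Take a shortest zigzag with heights $0,-2,2,0$, and transport its middle pair to $(q,p)$. Its endpoints $y,y'$ then satisfy $\rho(y,y')=8$ and
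$$\rho(y,w)=4+h(w),\qquad \rho(y',w)=4-h(w)\qquad\text{whenever }q\le w\le p.$$
In particular, $(y',z_0,z_1)$ is similar to $(y,z_0,z_1)$. Transporting $p_1$, we obtain $p'\ge z_0,z_1$ of height $1$ with $\rho(y,p')=3$. We also have $\rho(y,q_2)=3$ and $q_2\le z_0\le p'$.

Next take shortest zigzags with heights $0,-1,0,1$ and $0,1,0,-1$. After transport, they have the same first point $\bar y$ and the same third point $\bar x$. Their last points $\bar p,\bar q$ satisfy $\bar q\le\bar x\le\bar p$ and $\rho(\bar y,\bar p)=\rho(\bar y,\bar q)=3$. Thus $(\bar y,\bar q,\bar p)$ is similar to $(y,q_2,p')$. Transporting $\bar x$, we obtain $x$ of height $0$ with $q_2\le x\le p'$ and $\rho(y,x)=2$. The zigzags through $p'$ and $q_2$ show that $\rho(x,z_1),\rho(x,z_2)\le2$.

Finally, $(y,z_1,z_2)$ is similar to $(y',z_1,z_2)$. Transporting $x$, we obtain $x'$ of height $0$ with $\rho(y',x')=2$ and $\rho(x',z_1),\rho(x',z_2)\le2$. Since $\rho(y,y')=8$, we have $\rho(x,x')\ge4$. So the quadruple $(z_1,x,z_2,x')$ has $\rho$-sides $2$ and $\rho$-diagonals $4$. By Lemma \ref{L:double} and the injectivity of $\psi$, it is a square for $d$, of side $c=|z_0z_1|$.

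By Lemma \ref{L:flip}, the pair $(z_1,z_2)$ now has a $(c,c)$-valley $m$, which lies in $I(z_1,z_2)$. The points at distances $u$ and $v$ from $m$ on geodesics to $z_1$ and $z_2$ are $u+v$ apart and have $m$ as a $(u,v)$-valley. The same lemma gives a $(u,v)$-rectangle.
\end{proof}

We keep the constant $c$, but from now on the base point $a$ varies. A \emph{join of $x$ and $y$ over $a$} is a point $j\in I(x,y)$ with $x,y\le_a j$. Necessarily $|aj|=\frac12\per(a,x,y)$.

\begin{lemma}\label{L:median}
If $\per(a,x,y)\le2D$, then $(a,x,y)$ has a median, and $x,y$ have a join over $a$. Moreover, if for some $c'>0$ every triple with a side of length at most $c'$ has a median, then every triple has a median.
\end{lemma}

\begin{proof}
First suppose $|xy|\le c$. Take a $(u,v)$-rectangle $(m_0,x_0,j_0,y_0)$ with $u+v=|xy|$ and $u-v=|ax|-|ay|$. By Lemma \ref{L:prolong}, there is $a_0$ with $m_0\in I(a_0,j_0)$ and $|a_0j_0|=\frac12\per(a,x,y)$. Then $(a_0,x_0,y_0)$ is congruent to $(a,x,y)$, and we transport $m_0$ and $j_0$.

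In general, if $x',y'$ lie in this order on a geodesic from $x$ to $y$, then $\per(a,x',y')\le\per(a,x,y)$. Cut such a geodesic into pieces of length at most $c/2$, and reroute each piece through a median with $a$. We obtain a zigzag for $\le_a$ of length $|xy|$ with steps of length at most $c/2$. By the first case, adjacent steps in opposite directions can be interchanged. Putting all the downward steps first gives a median, and putting them last gives a join. The first of these rearrangements uses only medians of triples with a short side, which proves the last assertion.
\end{proof}

\begin{lemma}\label{L:four}
Suppose that $x_1,\ldots,x_4\in M$ and $r_1,\ldots,r_4\ge0$ satisfy $|x_ix_j|\le\min(c,r_i+r_j)$ for all $i,j$. Then the balls $\bar B(x_i;r_i)$ have a common point.
\end{lemma}

\begin{proof}
Let $Q=[0,c]^2$ with the $\ell^1$ metric. We first embed in $M$ any finite product grid in $Q$ containing $(0,0)$. Take a square $(m,x,j,y)$ of side $c$. We define $\phi$ on the grid so that distances between adjacent points are preserved and
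\begin{equation}\label{E:grid}
d(m,\phi(s,t))=2c-s-t,\qquad d(y,\phi(s,t))=c+s-t.
\end{equation}
Let $\phi(s,0)$ and $\phi(0,t)$ run along geodesics from $j$ to $x$ and to $y$. Suppose that $\phi$ is defined at the corners $(s,t)$, $(s+u,t)$ and $(s,t+v)$ of a cell. The images of the last two are exactly $u+v$ apart, by the second equation in \eqref{E:grid}. Let $\phi(s+u,t+v)$ be a median of these two points and $m$. It is at distances $v$ and $u$ from them and satisfies \eqref{E:grid}. This completes the definition. Paths in the grid show that $\phi$ does not increase distances, and \eqref{E:grid} shows that it does not decrease them.

It is well known that every four-point metric space embeds in the $\ell^1$ plane. Explicitly, write $d_{ij}=|x_ix_j|$ with indices modulo $4$, labelled so that $d_{13}+d_{24}$ is the largest of the three sums of opposite distances. Put $2l_i=d_{i,i-1}+d_{i,i+1}-d_{i-1,i+1}$, $2u=d_{13}+d_{24}-d_{14}-d_{23}$ and $2v=d_{13}+d_{24}-d_{12}-d_{34}$, and use the points
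$$(-l_1,0),\quad (u,-l_2),\quad (u+l_3,v),\quad (0,v+l_4).$$
After a translation these lie in $Q$. The $\ell^1$ plane is isometric to the $\ell^\infty$ plane, so the four balls about them have a common point. Truncating its coordinates, we may take this point in $Q$. Embed the five points in $M$ and transport the first four to $x_1,\ldots,x_4$.
\end{proof}

We now determine the triangles of $M$. Let $C$ be the supremum of their perimeters, so that $2D\le C\le3D$. A \emph{tripod with legs $(p,q,r)$} is a triple $(x,y,z)$ together with a median $o$ at distances $p,q,r$ from $x,y,z$.

Suppose that we are given such a tripod, and that $0\le t\le q$ and $p+r+t\le D$. Let $o'\in I(o,y)$ be at distance $t$ from $o$. Since $\per(z,x,o')=2(p+r+t)$, there is a join $x'$ of $x$ and $o'$ over $z$. Then $|x'o'|=p$ and
\begin{equation}\label{E:shift}
|xx'|=t,\qquad |x'z|=|xz|+t,\qquad |x'y|=|xy|-t.
\end{equation}
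Thus $(x',y,z)$ and $o'$ form a tripod with legs $(p,q-t,r+t)$. We call this operation a \emph{shift}.

\begin{prop}\label{P:tripod}
Every triple in $M$ has a median. If $p,q,r\ge0$ have pairwise sums at most $D$ and $2(p+q+r)<C$, then there is a tripod with legs $(p,q,r)$.
\end{prop}

\begin{proof}
Let $C_0\ge2D$ be the supremum of the perimeters of the triples that have a median. If $0\le2S<C_0$, then by shortening legs we find a tripod whose legs have sum $S$. The possible legs with sum $S$ and pairwise sums at most $D$ form the simplex $p,q,r\ge\max(0,S-D)$, and any two of its points are connected by at most two shifts. This proves the second assertion with $C_0$ in place of $C$. By transport, every triple of perimeter less than $C_0$ has a median.

It remains to show that every triple has a median, for then $C=C_0$. If $D=\infty$ or $C_0>2D$, this follows from Lemma \ref{L:median}. So assume $C_0=2D<\infty$, and let $|ab|=D$.

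We claim that $I(a,b)\setminus\{a,b\}$ is open. Let $x$ belong to it, and let $|xx'|\le\min(|ax|,|bx|)$. By Lemma \ref{L:median}, $x$ and $x'$ have joins $j_a$ over $a$ and $j_b$ over $b$. We have
$$|xj_a|+|xj_b|-|j_aj_b|\ \ge\ (|xj_a|-|x'j_a|)+(|xj_b|-|x'j_b|)\ =\ |ax'|+|bx'|-D.$$
The triple $(x,j_a,j_b)$ has perimeter at most $2|xx'|$, so it has a median $w$. If $x'\notin I(a,b)$, the inequality shows that $w\neq x$. But $x\le_a w$ and $x\le_b w$, so $x$ is a median of $(a,b,w)$, a triple of perimeter $2D+2|xw|>C_0$. This proves the claim.

Next, $M\setminus\{a,b\}$ is path-connected. Indeed, a short piece of geodesic centered at $a$ or $b$ forms two sides of a small square, by homogeneity, and can be replaced by the other two sides. Therefore $I(a,b)=M$. Every $a$ has such a $b$, and so $\per(a,x,y)\le|ax|+|xb|+|by|+|ya|=2D$ for all $a,x,y$. Lemma \ref{L:median} now applies to every triple.
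\end{proof}

For finite $A\subseteq M$, let $K^\circ(A)$ be the open convex set of functions satisfying \eqref{E:K} with all inequalities strict (those involving two points being imposed for $a\ne b$). Say that $x$ is \emph{generic over $A$} if $d_x\in K^\circ(A)$. The next lemma says that a generic point can move toward some points of $A$ and away from the others, in any pattern. The passage from four balls to many in its proof is a local form of theorems of Lindenstrauss \cite{Lin} and of Miesch and Pav\'on \cite{MP}.

\begin{lemma}\label{L:allmoves}
If $x$ is generic over $A$ and $\sigma\in\{-1,1\}^A$, then there is a $\sigma$-move of positive length from $x$.
\end{lemma}

\begin{proof}
For $|A|=1$ this is clear. If $A=\{y,z\}$, the tripod on $(x,y,z)$ has positive legs $(p,q,r)$, with $p+q,p+r<D$ and $2(p+q+r)<C$. The median is a move toward both points. A tripod with legs $(p+t,q,r)$ gives, after transport, a move away from both. The two mixed moves are given by \eqref{E:shift}.

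For the general case, call $F\subseteq M$ a \emph{cone} if $I(x,w)\subseteq F$ for all $w\in F$ and, for all small $t>0$, any $w,w'\in F$ at distance $t$ from $x$ lie in $I(x,w'')$ for some $w''\in F$ at distance $2t$ from $x$. By iteration, if $k$ is fixed and $t$ is small, any $2^k$ points of a cone at distance $t$ from $x$ lie in $I(x,w)$ for a single point $w$ of the cone at distance $2^kt$ from $x$.

\emph{Claim. If $b_1,\ldots,b_n\in\bar B(x;c/2)$ and $|b_ib_j|<|xb_i|+|xb_j|$ for all $i,j$, then $\bigcap_iI(x,b_i)\ne\{x\}$.}

For $n\le3$, apply Lemma \ref{L:four} to $\bar B(x;t)$ and the balls $\bar B(b_i;|xb_i|-t)$, with $t$ small. Suppose $n>3$. The set $F=I(x,b_1)\cap I(x,b_2)$ is a cone: for $w''$ take a common point of
$$\bar B(w;t),\quad \bar B(w';t),\quad \bar B(b_1;|xb_1|-2t),\quad \bar B(b_2;|xb_2|-2t).$$
By the case $n=3$, there are points $w_i\in F\cap I(x,b_i)$ for $3\le i\le n$, all at the same small positive distance from $x$. They lie in $I(x,b)$ for some $b\in F$. Then $|bb_i|<|xb|+|xb_i|$, and the claim follows by induction applied to $b,b_3,\ldots,b_n$.

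Now for $a\in A$ let $F_a=\{w:|wa|=|xa|+\sigma(a)|xw|\}$. This is a cone. Indeed, if $\sigma(a)=-1$, we find $w''$ on a geodesic from a median of $(a,w,w')$ to $a$. If $\sigma(a)=1$, we find it by prolonging a geodesic from $a$ beyond a join of $w$ and $w'$ over $a$; this is possible once $|xa|+2t\le D$. By the case $|A|=2$, there are points $w_{aa'}=w_{a'a}\in F_a\cap F_{a'}$, all at the same small positive distance from $x$. Choose $b_a\in F_a\cap\bar B(x;c/2)$ such that $I(x,b_a)$ contains $w_{aa'}$ for every $a'$. The claim applies to the points $b_a$ and gives $\bigcap_aF_a\ne\{x\}$.
\end{proof}

\begin{prop}\label{P:inj}
$M$ is $(D,C)$-injective.
\end{prop}

\begin{proof}
Let $A\subseteq M$ be finite and $f\in K(A)$. If $2|ab|=C$ for some $a,b\in A$, then $g(b)=D-g(a)$ for every $g\in K(A)$, so we may delete $b$. We thus assume that $2|ab|<C$ for all $a,b\in A$. By Lemma \ref{L:prolong}, we may also assume $|A|\ge2$.

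First suppose that some $x$ is generic over $A$, and put $g=d_x$. If $t>0$ and $g+t\sigma\in K^\circ(A)$, then Lemmas \ref{L:moves} and \ref{L:allmoves} give a $\sigma$-move of length $t$ from $x$. For arbitrary $g'\in K^\circ(A)$, write $g'-g=\sum_\sigma t_\sigma\sigma$ with $t_\sigma\ge0$ and $\sum_\sigma t_\sigma=\|g'-g\|$. Make a $\sigma$-move of length $t_\sigma/N$ for each $\sigma$ in turn, and repeat this $N$ times. For large $N$, the resulting path of functions stays close to the segment from $g$ to $g'$, and hence in $K^\circ(A)$, so all the moves exist. Therefore $g'$ is realized within distance $\|g'-g\|$ of $x$. Applying this successively to the functions $f+2^{-n}(g-f)\in K^\circ(A)$, we see that $f$ is realized by a limit of generic points.

It remains to find one generic point. For distinct $a,b\in A$, a tripod with legs $(p,|ab|/2,|ab|/2)$ and small $p>0$ gives a point generic over $\{a,b\}$. By the previous paragraph and three-point homogeneity, every point of $M$ is then a limit of points generic over $\{a,b\}$. These points thus form a dense open set. The intersection of these finitely many sets is nonempty.
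\end{proof}

\section{The Case of Locally Unique Geodesics}

In this section, we assume that sufficiently close points are joined by only one geodesic. After rescaling, $D>100$ and any $x,y$ with $|xy|\le100$ are joined by a unique geodesic $[x,y]$. We do not know in advance that $[x,y]$ depends continuously on its endpoints. Our substitute for compactness is the following maximum principle.

\begin{lemma}\label{L:max}
Let $\gamma,\gamma':[s,s']\to M$ be geodesics of length at most $100$, and let $p,p'\in M$. If $d(p,\gamma(t))\le d(p',\gamma'(t))$ for $t=s$ and $t=s'$, then the same holds for all $t\in[s,s']$.
\end{lemma}

\begin{proof}
Otherwise, there is a subinterval $[t_1,t_2]$ such that equality holds at its ends and the inequality fails inside it. An isometry taking $(p,\gamma(t_1),\gamma(t_2))$ to $(p',\gamma'(t_1),\gamma'(t_2))$ takes $\gamma(t)$ to $\gamma'(t)$ for all $t\in[t_1,t_2]$, a contradiction.
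\end{proof}

We say that geodesics \emph{branch} if two distinct geodesics with the same domain agree on a nondegenerate interval.

\begin{prop}\label{P:tree}
If geodesics branch, then $M$ is isometric to $T_\mu$ for some $\mu\ge3$.
\end{prop}

\begin{proof}
By restricting and prolonging, we obtain, for every small $t_0>0$, geodesics $\alpha,\beta:[0,10]\to M$ that agree exactly on $[0,t_0]$.

Fix $m\in M$. We show that the germ of $[m,z]$ at $m$ is a locally constant function of $z\in B(m;10)\setminus\{m\}$. Let $\gamma:[0,L]\to M$ parametrize $[m,z]$, and take $\alpha,\beta$ as above with $t_0<L$. If $z'$ is close enough to $z$ and $L'=|mz'|$, then $t_0<L'<10$ and $|z'z|\le d(\beta(L'),\alpha(L))$, since $\beta(L)\ne\alpha(L)$. Also $|z'm|=d(\beta(L'),\alpha(0))$. Lemma \ref{L:max} gives
$$d(z',\gamma(t_0))\le d(\beta(L'),\alpha(t_0))=L'-t_0.$$
Thus $\gamma(t_0)\in[m,z']$, as required.

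Consequently, if $m$ is an interior point of $[x,y]$, every path from $x$ to $y$ in $B(m;10)$ passes through $m$. So there is no simple closed curve of length less than $5$. Let $\lambda\ge5$ be the infimum of the lengths of simple closed curves. The union of two distinct arcs with the same endpoints contains a simple closed curve. Hence every arc of length less than $\lambda/2$ is the unique geodesic between its endpoints.

Suppose $\lambda<\infty$, and take a simple closed curve of length $\ell<3\lambda/2$. Three equally spaced points on it are at mutual distance $\ell/3$ and have no median. On the other hand, from a branch point there issue three geodesics of length $\ell/6$ with distinct germs. Any two of them form an arc of length $\ell/3$, so their ends are at mutual distance $\ell/3$ and do have a median. This contradicts homogeneity. Hence $\lambda=\infty$ and $M$ is an $\R$-tree. By homogeneity, all its points have the same valency, which is at least $3$.
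\end{proof}

For the rest of the section, geodesics do not branch. If some geodesic segment has nonempty interior in $M$, then by homogeneity $M$ is locally isometric to $\R$, so it is a line or a circle. We therefore assume that every segment has empty interior. For $0<|xy|\le10$, let $\gamma_{xy}:[-20,20]\to M$ be the unique geodesic with $\gamma_{xy}(0)=x$ and $\gamma_{xy}(|xy|)=y$.

\begin{lemma}\label{L:cont}
The map $(x,y,t)\mapsto\gamma_{xy}(t)$ is continuous.
\end{lemma}

\begin{proof}
Let $x_n\to x$ and $y_n\to y$. Put $\gamma=\gamma_{xy}$ and $s=|xy|$, fix $\tau\in(-20,20)\setminus\{0,s\}$, and let $f_n(t)=d(\gamma(\tau),\gamma_{x_ny_n}(t))$. Then $f_n(0)\to|\tau|$ and $f_n(s)\to|s-\tau|$. Since geodesics are $1$-Lipschitz, it suffices to show that $f_n(\tau)\to0$. For small $\epsilon>0$, choose $p$ off $\gamma$ within $\epsilon$ of $\gamma(\tau)$. For $|u|\le\epsilon$, put $g_u(t)=d(p,\gamma(t+u))$. This differs from $|t+u-\tau|$ by at most $\epsilon$.

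Suppose $0<\tau<s$. By the intermediate value theorem, we can choose $u$ with $g_u(0)-g_u(s)=2\tau-s$. As $p$ is off $\gamma$, we have $g_u(0)+g_u(s)>s$. Hence $g_u(0)>\tau$ and $g_u(s)>s-\tau$. For large $n$, Lemma \ref{L:max} gives $f_n(\tau)\le g_u(\tau)\le2\epsilon$.

Suppose $\tau>s$; the case $\tau<0$ is symmetric. Choose $u$ with $g_u(0)+g_u(s)=2\tau-s$. As geodesics do not branch, $g_u(0)-g_u(s)<s$. Hence $g_u(0)<f_n(0)$ and $g_u(s)>f_n(s)$ for large $n$. By Lemma \ref{L:max} on $[0,\tau]$, we must have $f_n(\tau)<g_u(\tau)\le2\epsilon$.
\end{proof}

\begin{lemma}\label{L:plane}
$M$ contains an isometric copy of a ball in a two-dimensional space form.
\end{lemma}

\begin{proof}
Choose distinct points $a_1,a_2,a_3$ at mutual distances at most $1$, with $a_3$ off $\gamma_{a_1a_2}$. Let $P$ be the closed set of points fixed by every isometry that fixes $a_1,a_2,a_3$. If $x,y\in P$ and $0<|xy|\le10$, then $\gamma_{xy}$ lies in $P$. By four-point homogeneity, the distances to $a_1,a_2,a_3$ define a continuous \emph{injection} $P\to\R^3$.

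We claim that $P\cap\bar B(o;1)$ is compact for every $o\in P$. Suppose not, and put $U=P\cap B(o;1)$. If $P\cap\bar B(q;\epsilon)$ were compact for some $q\in U$ and $\epsilon\in(0,1]$, then by Lemma \ref{L:cont} the set
$$\{q\}\cup\{\gamma_{qy}(t)\ :\ y\in P,\ |qy|=\epsilon,\ 0\le t\le2\}$$
would be a compact set containing $P\cap\bar B(o;1)$. So compact subsets of $P$ are nowhere dense in $U$, and by Baire's theorem countably many of them cannot cover $U$.

Put $K_0=\{o\}$. Given a compact set $K_i\subseteq P\cap\bar B(o;i)$ with $i\le3$, the union of $K_i$ and the geodesics $\gamma_{xy}$ for distinct $x,y\in K_i$ is $\sigma$-compact. Choose $p\in U$ outside it, and let $K_{i+1}$ be the union of the segments $[p,x]$ for $x\in K_i$. These segments meet only at $p$. Hence $K_{i+1}\subseteq P\cap\bar B(o;i+1)$ is homeomorphic to the cone over $K_i$. Then $K_4$ is a four-dimensional simplex embedded in $\R^3$, which is impossible. This proves the claim.

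Let $P_0$ be the set of points joined to $a_1$ by a rectifiable path in $P$, with its length metric. This metric agrees with $d$ on pairs with $d\le10$, so $P_0$ is a $G$-space. By Lemma \ref{L:max}, it satisfies the hypothesis of Fact \ref{F:bus}. Its dimension at $a_1$ is at least $2$, by the choice of $a_3$.
\end{proof}

\begin{prop}\label{P:form}
$M$ is a space form.
\end{prop}

\begin{proof}
Rescale so that the ball in Lemma \ref{L:plane} has curvature $1$, $0$ or $-1$, and let $S(t)$ be $\sin t$, $t$ or $\sinh t$ accordingly. Every sufficiently small triangle of $M$ can be transported into that ball together with its sides. So small triangles obey the trigonometry of the model plane.

Fix $o\in M$, and let $\Sigma$ be the set of germs of geodesics issuing from $o$. The law of cosines defines the angle between two germs. Put $k_\alpha(\xi)=\cos\angle(\alpha,\xi)$ for $\alpha,\xi\in\Sigma$. Let $x,y$ be close to $o$, let $z\in[x,y]$, and let $\alpha,\beta,\zeta$ be the directions of $x,y,z$ from $o$. Then
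\begin{equation}\label{E:stewart}
S(|oz|)S(|xy|)\,k_\zeta=S(|ox|)S(|zy|)\,k_\alpha+S(|oy|)S(|xz|)\,k_\beta,
\end{equation}
where the left side is $0$ if $z=o$. To see this in curvature $1$, start from Stewart's formula
$$\cos|pz|\,\sin|xy|=\cos|px|\,\sin|zy|+\cos|py|\,\sin|xz|$$
for a point $p$ near $o$. Expand the cosines by the law of cosines at $o$, and subtract $\cos|op|$ times the formula for $p=o$. The other two curvatures are handled in the same way.

By \eqref{E:stewart}, the nonnegative multiples of the functions $k_\alpha$ form a vector space $V$. The formula $\langle sk_\alpha,tk_\beta\rangle=st\,k_\alpha(\beta)$ defines an inner product on $V$ with unit sphere $\Sigma$. By the law of cosines, a small ball about $o$ is isometric to a ball in the model space $X$ with tangent space $V$. Since $M$ is complete, so is $V$. Thus $X$ is a space form of dimension at least $2$.

By homogeneity, all balls of some fixed radius in $M$ are isometric to balls of that radius in $X$. Isometries between balls of $X$ extend uniquely to $X$, and $X$ is simply connected, so the usual continuation along paths gives a surjective local isometry $\Phi:X\to M$. A local geodesic $\R\to M$ is determined by any short piece, so any two of them are conjugate under an isometry. It follows that $d(\Phi(x),\Phi(y))$ depends only on the distance from $x$ to $y$ in $X$.

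Suppose that $\Phi$ identifies two points at distance $\ell>0$. Then it is constant on every sphere of radius $\ell$. These spheres are connected and $\Phi$ is locally injective, so they are single points. Hence $X$ is a round sphere and $M$ is the corresponding projective space. But projective space is not three-point homogeneous: it contains two equilateral triples of side $\pi/3$, only one of which lies on a closed geodesic. So $\Phi$ is injective, and hence an isometry.
\end{proof}

Propositions \ref{P:inj}, \ref{P:tree} and \ref{P:form} complete the proof of Theorem \ref{T:main}. \qed

\section{Consequences of the Classification}

We begin with the separable case, which answers the two questions of \cite[Section 3]{LP1} about finite and compact subsets. All spaces are assumed to have more than one point.

\begin{cor}\label{C:polish}
A complete separable length space is ultrahomogeneous if and only if it is four-point homogeneous, if and only if it is a space form or one of the spaces $\U(D,C)$. All isometries between its compact subsets extend if and only if it is a finite-dimensional space form or one of the spaces $\U(D,C)$.
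\end{cor}

\begin{proof}
Only the last statement needs proof, and the case of finite-dimensional space forms is classical. An infinite-dimensional separable space form has a compact subset with dense span and a non-surjective isometric self-embedding. The restriction of the latter to the former does not extend to a surjective isometry.

For $\U(D,C)$ we repeat Huhunai\v svili's argument for the Urysohn space (see \cite{Mel}). Let $A$ be compact, $f\in K(A)$, and $A_n$ a finite $2^{-n}$-net in $A$. If $x_n$ realizes $f$ on $A_n$, then by Lemma \ref{L:amalg} some $x_{n+1}$ within $2^{1-n}$ of $x_n$ realizes $f$ on $A_{n+1}$. The limit realizes $f$, and we conclude by back-and-forth.
\end{proof}

Inspecting the list, we see that universality can be replaced in the definitions of Urysohn's spaces by the presence of one small configuration.

\begin{cor}
Let $M$ be a complete, separable, four-point homogeneous length space.
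\begin{enumerate}
\item If $M$ is unbounded and some pair of points has two midpoints, then $M$ is the Urysohn space.
\item If $M$ has diameter $1$ and contains three points at mutual distance $1$, then $M$ is the Urysohn sphere.
\end{enumerate}
\end{cor}

We now view complete metric spaces of diameter $1$ as structures in the empty continuous signature. For $1\le n\le\infty$, let $\mathbb S^n$ be the separable round sphere of dimension $n$ and diameter $1$.

\begin{cor}\label{C:qe}
A complete length space of diameter $1$ has quantifier elimination if and only if it is elementarily equivalent to $\mathbb S^n$ for some $1\le n\le\infty$ or to $\U(1,C)$ for some $C\in[2,3]$.
\end{cor}

\begin{proof}
For complete spaces, being a length space amounts to the existence of approximate midpoints, which is an elementary property. If the theory eliminates quantifiers, then a strongly $\omega$-homogeneous model is ultrahomogeneous. By Theorem \ref{T:main}, this model is a round sphere or is $(1,C)$-injective. The finite partial isometries form a back-and-forth system between any two $(1,C)$-injective spaces, and between any two infinite-dimensional round spheres of diameter $1$. This gives one implication.

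For the converse, it suffices to see that the finite partial isometries form a back-and-forth system in a nonprincipal ultrapower, over $\mathbb N$, of each listed space. An ultrapower of a round sphere is a round sphere. We check that an ultrapower of $\U(1,C)$ is $(1,C)$-injective. Let the finite tuple $A$ be represented by tuples $A_k$, and let $f\in K(A)$. The polytopes $K(A_k)$ are nonempty and are defined by linear inequalities with a fixed coefficient matrix. By Hoffman's theorem \cite{Hof}, the distance from $f$ to $K(A_k)$ is at most a constant times the largest violation of these inequalities, and this tends to $0$ along the ultrafilter. So $f$ is realized.
\end{proof}

The proof also shows that every $\omega_1$-saturated model of the theory of $\U(1,C)$ is $(1,C)$-injective. We can now say how far the dichotomy of \cite[Theorem 2.4]{Gold} extends. It is trivial for finite-dimensional spheres, and it fails for $\mathbb S^\infty$, where reflections in hyperplanes are definable. Apart from antipodes, this is the only exception. As in \cite{Gold}, the proof combines a computation of definable closure with connectedness.

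\begin{cor}
Let $M$ be a complete length space of diameter $1$ with quantifier elimination, not elementarily equivalent to $\mathbb S^\infty$. If $f:M^n\to M$ is definable with parameters, then one of the following holds:
\begin{enumerate}
\item $f$ has relatively compact range;
\item $f$ is a coordinate projection;
\item $M\equiv\U(1,2)$, and $f$ is a coordinate projection followed by the antipodal map.
\end{enumerate}
\end{cor}

\begin{proof}
By Corollary \ref{C:qe}, we may assume $M\equiv\U(1,C)$. If $C=2$, let $x^*$ be the antipode of $x$, which is a definable function of $x$. If $C>2$, put $x^*=x$. Let $f$ be definable over a nonempty countable set $A=A^*\subseteq M$, and let $\tilde f$ be its extension to an $\omega_1$-saturated $N\succeq M$.

Suppose that $B=B^*$ is countable and $y\notin\bar B$. For some $\delta\in(0,1]$ we have $\delta\le2|yb|\le C-\delta$ for all $b\in B$. By injectivity and saturation, some point at distance $\delta$ from $y$ has the same distances to $B$, and hence the same type over $B$. Thus $\dcl(B)=\bar B$, and so
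\begin{equation}\label{E:dcl}
\tilde f(x)\in\bar A\cup\{x_1,x_1^*,\ldots,x_n,x_n^*\}\qquad\text{for all }x\in N^n.
\end{equation}

By quantifier elimination, the $n$-types over $A$ are the extensions of the metric of $A$ to a pseudometric on $A\cup\{x_1,\ldots,x_n\}$ with distances at most $1$ and perimeters at most $C$. They form a convex set, and the logic topology is that of pointwise convergence. Call $x$, or its type, \emph{free} if each $x_i$ is at positive distance from $A\cup\{x_j,x_j^*:j\ne i\}$. A segment joining two free types consists of free types, with a uniform lower bound on these distances. By \eqref{E:dcl}, the nonzero values of the continuous functions $d(\tilde f(x),x_i)$ and $d(\tilde f(x),x_i^*)$ on such a segment are bounded away from $0$. So each of these functions vanishes on all free types or on none. Hence one of the conditions $\tilde f(x)=x_i$, $\tilde f(x)=x_i^*$, $\tilde f(x)\in\bar A$ holds for all free $x$.

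Free tuples are dense in $N^n$. Indeed, given $x$, let the coordinates of $w$ be at distance $1/2$ from each other and from every point of $Ax$. A proper convex combination of the types of $(x,x)$ and $(x,w)$ over $A$ is realized by a pair $(x,x')$ with $x'$ free, and $x'$ is close to $x$ if the second weight is small. So the same condition holds on all of $N^n$. Finally, if $\tilde f(N^n)\subseteq\bar A$, then $\tilde f(N^n)$ is totally bounded, since otherwise saturation would give a value at positive distance from $A$.
\end{proof}

We close with a question about the one homogeneity assumption left between Theorem \ref{T:main} and the locally compact theorem of Busemann and Tits.

\begin{question}
What are the complete, three-point homogeneous length spaces? In particular, if such a space has arbitrarily close pairs of points joined by several geodesics, must every triple have a median, as in Remark \ref{R:three} and Proposition \ref{P:tripod}?
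\end{question}

\end{document}
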